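\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\allowdisplaybreaks
\title[Gauss curvature flows in Riemannian manifolds]{Flow by powers of the Gauss curvature in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E10, 35K55, 35K96, 53C21}

\begin{abstract}
Let $\Omega_0$ be a compact domain with strictly convex boundary in a Riemannian manifold of dimension $n+1$. We show that the flow by any power $\alpha>0$ of the Gauss curvature contracts $\partial\Omega_0$ to a point if and only if $\Omega_0$ carries a strictly convex function. The rescaled hypersurfaces then converge smoothly, at a power rate, to a round sphere if $\alpha>\frac1{n+2}$ and to an ellipsoid if $\alpha=\frac1{n+2}$. This applies to every closed embedded strictly convex hypersurface of a Cartan--Hadamard manifold and, for $n\ge2$, of a complete manifold of nonnegative sectional curvature. It extends the theorem of Chen and Huang for space forms.
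\end{abstract}

\maketitle

\section{Introduction}

A basic question about a parabolic flow of hypersurfaces is whether it shrinks every convex hypersurface to a round point. We study it for the flow by powers of the Gauss curvature in a smooth Riemannian manifold $(N^{n+1},\bar g)$, $n\geq1$:
\begin{equation}\label{flow}
\partial_tX=-K^\alpha\nu,\qquad X(\cdot,0)=X_0,\qquad \alpha>0.
\end{equation}
Here $X:M\times[0,T)\to N$, $\nu$ is the outer unit normal of the closed hypersurface $M_t=X(M,t)$, and $K$ is the product of its principal curvatures. A hypersurface is \emph{strictly convex} if its principal curvatures are positive, and a smooth function is \emph{strictly convex} if its Hessian is positive definite.

In Euclidean space the flow goes back to Firey \cite{F}. Contraction to a point is due to Tso \cite{Tso} for $\alpha=1$ and to Chow \cite{Chow85} for all $\alpha>0$. The limit shape was found by Gage--Hamilton \cite{GH} for $n=\alpha=1$, by Chow \cite{Chow85} for $\alpha=\frac1n$, and by Andrews for $n=2$, $\alpha=1$ \cite{A99} and for curves \cite{A03}. For all $\alpha>\frac1{n+2}$, the entropy method of Guan--Ni \cite{GN} and Andrews--Guan--Ni \cite{AGN} gives convergence to a soliton, which is a sphere by the theorem of Brendle--Choi--Daskalopoulos \cite{BCD}. At the affine invariant exponent $\alpha=\frac1{n+2}$ the limit is an ellipsoid \cite{A96}. Below this exponent the rescaled flow can degenerate, even in the plane \cite{A02}.

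In a curved ambient space it is harder to preserve convexity. Huisken's theorem \cite{Hu} for the mean curvature flow requires the principal curvatures to be large in terms of the ambient curvature and its derivative. Andrews \cite{A94} treated speeds modelled on the harmonic mean curvature, assuming that the sectional curvature is at least $-k^2$ and the principal curvatures exceed $k\ge0$. Xu \cite{Xu} showed that the harmonic mean curvature flow contracts strictly convex hypersurfaces of Cartan--Hadamard manifolds to points. In the recent paper \cite{Hong} it is described as the only flow known to do so while preserving convexity.

For \eqref{flow}, after results in three-dimensional space forms \cite{McCoy,HLWZ}, Chen and Huang \cite{CH} proved that strictly convex hypersurfaces of $\mathbb S^{n+1}$ and $\mathbb H^{n+1}$ contract to a point for all $\alpha>0$, and to a round point for $\alpha>\frac1{n+2}$. This is the closest earlier result. Later work includes non-homogeneous flows in $\R^{n+1}$ \cite{GHL}, other speeds in $\mathbb H^{n+1}$ \cite{LWZ1}, and a free boundary problem in the ball \cite{LWZ2}. The proof in \cite{CH} rests on a projection which takes geodesics to straight lines. By Beltrami's theorem, such a projection exists only in constant curvature.

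We determine exactly when \eqref{flow} contracts the boundary of a convex domain to a point, with no assumption on the ambient curvature. The equation is parabolic at strictly convex hypersurfaces, so it has a unique smooth strictly convex solution on a maximal interval $[0,T)$.

\begin{theorem}\label{main}
Let $\Omega_0\subset N^{n+1}$ be a compact connected domain with nonempty, smooth, strictly convex boundary $M_0$, and let $\alpha>0$. If $\Omega_0$ carries a strictly convex function, then the following hold.
\begin{enumerate}
\item[(i)] $T<\infty$, the $M_t$ are embedded, their principal curvatures have a uniform positive lower bound, and $M_t$ converges to a point $q$ as $t\to T$.
\item[(ii)] Let $\alpha\ge\frac1{n+2}$ and $r(t)=\big((n\alpha+1)(T-t)\big)^{\frac1{n\alpha+1}}$. For $t$ near $T$, $\exp_q^{-1}(M_t)$ bounds a convex body in $T_qN$ whose support function $u$ satisfies
\[
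\big\|r(t)^{-1}u(\cdot,t)-u_E\big\|_{C^k(\Sn)}\le C_k\,r(t)^\gamma\qquad\text{for all }k\geq0,
\]
with $\gamma=\gamma(n,\alpha)>0$. Here $u_E$ is the support function of a body $E$, which is the unit ball if $\alpha>\frac1{n+2}$, and a centered ellipsoid with the volume of the unit ball if $\alpha=\frac1{n+2}$.
\end{enumerate}
Conversely, if $M_t$ converges to a point for some $\alpha>0$, then $\Omega_0$ carries a strictly convex function.
\end{theorem}

\begin{corollary}\label{cor}
Conclusions {\rm(i)} and {\rm(ii)} hold for a closed connected strictly convex hypersurface $M_0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $N$ is a Cartan--Hadamard manifold and $M_0$ is embedded.
\item[(b)] $M_0$ is the strictly convex boundary of a compact domain of nonnegative sectional curvature.
\item[(c)] $n\ge2$, $N$ is complete with nonnegative sectional curvature, and $M_0$ is immersed. (In this case the $M_t$ are only asserted to be immersed.)
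\end{enumerate}
\end{corollary}

The main theorem of \cite{CH} is contained in the cases $N=\mathbb H^{n+1}$ and $N=\mathbb S^{n+1}$. Even there, the critical exponent and the rate in (ii) go beyond \cite{CH}.

The main new step is the lower bound for the principal curvatures $\kappa_1\le\dots\le\kappa_n$. It is classical that a strictly convex function absorbs errors of size $\kappa_1^{-1}$ in maximum principle arguments; see \cite{Ge} and \cite[Section 3]{CH}. In variable curvature, however, the evolution of $\log\kappa_1$ contains errors as large as $\kappa_1^{-1}\kappa_2^{-2}$. We consider all the products $\kappa_1\cdots\kappa_j$ instead. In the evolution of $\log(\kappa_1\cdots\kappa_j)$ the dangerous terms involving only the first $j$ directions cancel, and the remaining error has size $\kappa_1^{-1}(1+\kappa_{j+1}^{-1})^2$. A lower bound for $\kappa_{j+1}$ therefore gives one for $\kappa_j$, and we descend from $j=n$ to $j=1$.

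For the asymptotics we view the flow in normal coordinates as a perturbation of the Euclidean one. We use the entropy of \cite{GN,AGN} with an exponentially small correction, an idea taken from \cite{CH}, where it is attributed to joint work with Guan. As in B\"or\"oczky--Guan \cite{BG}, this yields a weak soliton along a sequence of times. At the critical exponent the entropy does not control the eccentricity. We overcome this by an iteration of improvement-of-flatness type, which also gives the rate.

Section 2 collects the basic formulas. In Section 3 we prove part (i) and the converse. Section 4 contains the entropy argument and the estimates for the rescaled flow. Part (ii) and Corollary \ref{cor} are proved in Section 5.

\section{Preliminaries}

Throughout, $\Omega_0$ is a compact connected domain with strictly convex boundary $M_0$, and
\[
F=K^\alpha,\qquad m=n\alpha+1,\qquad H=\textstyle\sum_i\kappa_i,\qquad b_i=\kappa_i^{-1},
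\]
so that $b_1\ge\dots\ge b_n$. Ambient objects carry a bar. The second fundamental form is defined by $\bar\nabla_YZ=\nabla_YZ-h(Y,Z)\nu$, its inverse is $(b^{kl})$, and $\overline{\sec}$ is the ambient sectional curvature. The letters $c,C$ denote positive constants independent of time. We use the operator
\[
P=\frac1{\alpha F}\,\partial_t-b^{kl}\nabla_k\nabla_l .
\]
If a smooth function $f$ attains its minimum over $M\times[t_1,t_2]$ at a time larger than $t_1$, then $Pf\le0$ there. We call such a point a \emph{new minimum}, and define a new maximum in the same way. For $f>0$,
\begin{equation}\label{Plog}
P\log f=\frac{Pf}{f}+b^{kl}\nabla_k\log f\,\nabla_l\log f .
\end{equation}

\begin{lemma}\label{nested}
The map $X:M\times[0,T)\to N$ is injective and takes values in $\Omega_0$.
\end{lemma}

\begin{proof}
Since $F>0$, $X$ is a local diffeomorphism. Let $t_0>0$ be the supremum of the times $t$ for which $X$ maps $M\times[0,t]$ injectively into $\Omega_0$, and suppose $t_0<T$. If $X$ were injective on $M\times[0,t_0]$, then $M_{t_0}\subset\Int\Omega_0$, and by compactness $t_0$ could be increased. So $X(p,t_0)=X(p',s)=:y$ for some $(p',s)\ne(p,t_0)$ with $s\le t_0$.

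If $s<t_0$, a small neighborhood of $(p',s)$ is mapped onto a neighborhood of $y$ in $\Omega_0$. This contains $X(p,t)$ for $t$ slightly less than $t_0$, contradicting injectivity before $t_0$. If $s=t_0$, choose a unit vector $e\in T_yN$ having nonnegative inner product with both $\nu(p,t_0)$ and $\nu(p',t_0)$. By strict convexity, $\exp_y(\eps e)$ lies strictly on the outer side of both sheets for small $\eps>0$. Both sheets passed through this point before time $t_0$, which is again a contradiction.
\end{proof}

For $t<T$, the set $\Omega_t=\Omega_0\setminus X(M\times[0,t))$ is therefore a compact domain with boundary $M_t$. It is a retract of $\Omega_0$, hence connected. So $\Omega_T=\bigcap_{t<T}\Omega_t$ is a nonempty compact connected subset of $\Int\Omega_0$. Define the arrival time by $\Theta=t$ on $M_t$ and $\Theta=T$ on $\Omega_T$. It is continuous with values in $[0,T]$, and $\Omega_t=\{\Theta\ge t\}$. Outside $\Omega_T$ it is smooth, and
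\begin{equation}\label{arrival}
\bar\nabla\Theta=-F^{-1}\nu,\qquad \bar\nabla^2\Theta|_{TM_t}=-F^{-1}h .
\end{equation}

Next we record the commutation formulas, at a point where the orthonormal frame $e_1,\dots,e_n$ diagonalizes $h$. It matters that the error in \eqref{simons} involves no principal curvatures other than $\kappa_i$ and $\kappa_k$.

\begin{lemma}\label{comm}
Put $\cC_{ikl}=\nabla_ih_{kl}-\nabla_kh_{il}$ and $S_{ik}=\nabla_i\nabla_ih_{kk}-\nabla_k\nabla_kh_{ii}$, without summation. Then $|\cC_{ikl}|\le C$ and
\begin{equation}\label{simons}
|S_{ik}-\kappa_i\kappa_k(\kappa_k-\kappa_i)|\le C(1+\kappa_i+\kappa_k),
\end{equation}
where $C=C(n)\max_{\Omega_0}(|\bar R|+|\bar\nabla\bar R|)$.
\end{lemma}

\begin{proof}
The Codazzi equation reads $\cC_{ikl}=\langle\bar R(e_i,e_k)\nu,e_l\rangle$. Differentiation in the direction $e_p$ produces $\bar\nabla\bar R$ and products of $\bar R$ with $h(e_p,\cdot)$, so $|\nabla_p\cC|\le C(1+\kappa_p)$. For $i\neq k$, the Ricci identity and the Gauss equation give
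\begin{align*}
\nabla_i\nabla_ih_{kk}&=\nabla_i\nabla_kh_{ik}+\nabla_i\cC_{ikk}\\
&=\nabla_k\nabla_ih_{ik}+\big(\kappa_i\kappa_k+\overline{\sec}(e_i,e_k)\big)(\kappa_k-\kappa_i)+\nabla_i\cC_{ikk}.
\end{align*}
Finally, $\nabla_k\nabla_ih_{ik}=\nabla_k\nabla_kh_{ii}+\nabla_k\cC_{iki}$.
\end{proof}

Along \eqref{flow} we have $\partial_tg=-2Fh$ and $\bar\nabla_t\nu=\nabla F$. A frame evolving by $\partial_te_i=F\sum_kh_{ik}e_k$ stays orthonormal. At a point where it diagonalizes $h$, the standard variation formula (see \cite{A94}) reads
\begin{equation}\label{dth}
\partial_t\big(h(e_i,e_i)\big)=\nabla_i\nabla_iF+F\kappa_i^2+F\,\overline{\sec}(e_i,\nu).
\end{equation}

\begin{lemma}\label{evol}
Let $\phi$ be a smooth function on $\Omega_0$ with $\bar\nabla^2\phi\ge\bar g$, let $V$ be a smooth vector field on $\Omega_0$, and put $v=\langle V,\nu\rangle$. Then
\[
P\phi\le C-b_1,\qquad |PF-HF|\le Cb_1F,\qquad |Pv-Hv|\le C(1+b_1).
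\]
\end{lemma}

\begin{proof}
Since $\nabla_k\nabla_k\phi=\bar\nabla^2\phi(e_k,e_k)-\kappa_k\bar\nabla_\nu\phi$, we have
$P\phi=(n-\frac1\alpha)\bar\nabla_\nu\phi-\sum_kb_k\bar\nabla^2\phi(e_k,e_k)$.
By \eqref{dth}, $PF=F\big(H+\sum_kb_k\overline{\sec}(e_k,\nu)\big)$. For $v$ we compute
\begin{align*}
\partial_tv&=-F\langle\bar\nabla_\nu V,\nu\rangle+\alpha F\langle V,\nabla\log K\rangle,\\
\nabla_k\nabla_kv&=\langle\bar\nabla^2_{e_k,e_k}V,\nu\rangle+\kappa_k\big(2\langle\bar\nabla_{e_k}V,e_k\rangle-\langle\bar\nabla_\nu V,\nu\rangle\big)+\sum_l\nabla_kh_{lk}\langle V,e_l\rangle-\kappa_k^2v.
\end{align*}
As $\sum_kb_k\nabla_kh_{lk}=\nabla_l\log K+\sum_kb_k\cC_{klk}$, the terms containing $\nabla\log K$ cancel in $Pv$.
\end{proof}

In normal coordinates $y=(y^1,\dots,y^{n+1})$, a hat marks quantities computed in the Euclidean metric, and a dot denotes the Euclidean inner product.

\begin{lemma}\label{coord}
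Given $o\in N$ and $\eps_0>0$, there are a normal coordinate ball about $o$ and a constant $C$ with the following property. On any hypersurface in this ball with $\kappa_1\ge\eps_0$, there is a function $\omega$ such that $V\cdot\hat\nu=\omega\langle V,\nu\rangle$ for all vectors $V$, and
\[
|\omega-1|+\max_i|\hat\kappa_i/\kappa_i-1|\le C|y|\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the $\bar g$-length of the covector $V\mapsto V\cdot\hat\nu$. If $\Gamma$ denotes the Christoffel symbols, then $\hat h(Y,Y)=\omega h(Y,Y)+\Gamma(Y,Y)\cdot\hat\nu$. We have $\bar g_{ij}=\delta_{ij}+O(|y|^2)$, $\Gamma=O(|y|)$ and $h\ge\eps_0g$. Hence $(1-C|y|)h\le\hat h\le(1+C|y|)h$, and the min-max principle finishes the proof.
\end{proof}

We also need the following standard regularity statement. We include the argument because $K^\alpha$ need not be concave.

\begin{lemma}\label{reg}
Suppose that in a coordinate chart a smooth solution of \eqref{flow} is a graph $y^{n+1}=w(y',t)$ over $\{|y'|<\rho\}\times(t_1,t_2)$, with $|Dw|\le\Lambda$ and $\Lambda^{-1}\le\kappa_i\le\Lambda$. Then every derivative of $w$ is bounded on $\{|y'|<\rho/2\}\times(\frac{t_1+t_2}2,t_2)$. The bound depends only on the order, on $n,\alpha,\Lambda,\rho,t_2-t_1$, and on bounds for $\bar g_{ij}$, $\bar g^{ij}$ and their derivatives.
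\end{lemma}

\begin{proof}
With the convex side above the graph, the equation has the form
\[
w_t=a(y',w,Dw)\det\big(D^2w+Z(y',w,Dw)\big)^\alpha ,
\]
where $a>0$ and $Z$ are smooth, and $D^2w+Z$ ranges in a compact set of positive definite matrices. Differentiating in $t$, we see that the bounded function $w_t$ solves a linear uniformly parabolic equation with bounded coefficients. By the Krylov--Safonov theorem it satisfies an interior H\"older estimate.

On each time slice, $\det^{1/n}(D^2w+Z)$ is thus H\"older continuous, and $Z$ is Lipschitz as a function of $y'$. On the compact set of matrices in question, $\det^{1/n}$ agrees with a concave uniformly elliptic operator. So \cite[Theorems 6.6 and 8.1]{CC} give a spatial $C^{2,\beta}$ estimate. Since $w$ is Lipschitz in $t$, interpolation shows that $Dw$ and $D^2w$ are H\"older continuous in $t$ as well. Schauder estimates for the differentiated equations give the rest.
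\end{proof}

Whenever we use this lemma, the hypersurfaces will bound nested Euclidean convex sets containing a fixed ball, which supplies the local graphs and the gradient bound.

\section{Convergence to a point}

We begin with the inequality on which the paper rests. Put
\[
G_j=\log(\kappa_1\cdots\kappa_j)\quad(1\le j\le n),\qquad b_{n+1}=0.
\]
As $G_j$ need not be smooth, we work with upper support functions.

\begin{lemma}\label{key}
Let $1\le j\le n$ and $(p_0,t_0)\in M\times(0,T)$. Near $(p_0,t_0)$ there is a smooth function $\tilde G\ge G_j$ such that, at $(p_0,t_0)$, $\tilde G=G_j$ and
\begin{equation}\label{keyineq}
P\tilde G\ge\min\{1,\alpha^{-1}\}\,\kappa_n-C_0\,b_1(1+b_{j+1})^2 .
\end{equation}
The constant $C_0$ depends only on $n$, $\alpha$ and $\max_{\Omega_0}(|\bar R|+|\bar\nabla\bar R|)$, and $C_0=0$ in Euclidean space.
\end{lemma}

\begin{proof}
Choose an orthonormal frame at $(p_0,t_0)$ with $h_{kl}=\kappa_k\delta_{kl}$. Extend it by parallel transport along the $g(t_0)$-geodesics from $p_0$, and then in time as in \eqref{dth}. Let $I=\{1,\dots,j\}$ and $J=\{j+1,\dots,n\}$, and define
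\[
\tilde G=\log K-\log\det\big(h(e_a,e_c)\big)_{a,c\in J},
\]
an empty determinant being $1$. By eigenvalue interlacing the determinant is at most $\kappa_{j+1}\cdots\kappa_n$. So $\tilde G\ge G_j$, with equality at $(p_0,t_0)$.

The rest of the computation takes place at this point. Write $T_{k;pl}=b_kb_pb_l(\nabla_kh_{pl})^2$. Differentiating the determinants twice along the geodesic in the direction $e_k$, we get
\begin{align*}
b_k\nabla_k\nabla_k\tilde G&=\sum_{i\in I}b_kb_i\nabla_k\nabla_kh_{ii}-\sum_{(p,l)\notin J\times J}T_{k;pl},\\
\frac{b_k}{\alpha F}\nabla_k\nabla_kF&=\sum_lb_kb_l\nabla_k\nabla_kh_{ll}-\sum_{p,l}T_{k;pl}+\alpha b_k(\nabla_k\log K)^2 .
\end{align*}
Also $\partial_t\tilde G=\sum_{i\in I}b_i\,\partial_t\big(h(e_i,e_i)\big)$. Using \eqref{dth} and dropping the nonnegative terms $\alpha b_i(\nabla_i\log K)^2$, we obtain
\begin{equation}\label{three}
P\tilde G\ge\frac1\alpha\sum_{i\in I}\big(\kappa_i+b_i\,\overline{\sec}(e_i,\nu)\big)+\sum_{i\in I}\sum_{k=1}^nb_ib_kS_{ik}+Q,
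\end{equation}
where
\[
Q=\sum_{k=1}^n\ \sum_{(p,l)\notin J\times J}T_{k;pl}-\sum_{k\in I}\sum_{p,l}T_{k;pl}.
\]

Since $S_{ik}=-S_{ki}$, the terms with $k\in I$ in the double sum in \eqref{three} cancel. By \eqref{simons}, the others satisfy
\begin{align*}
\sum_{i\in I,\,a\in J}b_ib_aS_{ia}&\ge\sum_{i\in I,\,a\in J}\big(\kappa_a-\kappa_i-C(b_ib_a+b_a+b_i)\big)\\
&\ge\sum_{i\in I,\,a\in J}(\kappa_a-\kappa_i)-Cb_1(1+b_{j+1}).
\end{align*}

In $Q$, the terms with $k\in I$ and $(p,l)\notin J\times J$ cancel. Using $2\xi^2-\eta^2\ge-2(\eta-\xi)^2$, we find
\begin{align*}
Q&=\sum_{a\in J}\ \sum_{(p,l)\notin J\times J}T_{a;pl}-\sum_{i\in I}\sum_{a,c\in J}T_{i;ac}\\
&\ge\sum_{i\in I}\sum_{a,c\in J}b_ib_ab_c\big(2(\nabla_ah_{ic})^2-(\nabla_ih_{ac})^2\big)\\
&\ge-2\sum_{i\in I}\sum_{a,c\in J}b_ib_ab_c\,\cC_{iac}^2\ \ge\ -Cb_1b_{j+1}^2 .
\end{align*}

Finally, $\frac1\alpha\sum_{i\in I}\kappa_i+\sum_{i\in I,a\in J}(\kappa_a-\kappa_i)$ is at least $\kappa_n/\alpha$ if $j=n$, and at least $\kappa_1/\alpha+\kappa_n-\kappa_1$ if $j<n$. In both cases it is at least $\min\{1,\alpha^{-1}\}\kappa_n$.
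\end{proof}

From now on, except in the proof of the converse, $\Omega_0$ carries a strictly convex function $\phi$. We scale it so that $\bar\nabla^2\phi\ge\bar g$.

\begin{proposition}\label{lower}
There is $\eps_0>0$ such that $\kappa_1\ge\eps_0$ on $M\times[0,T)$. Moreover, $T<\infty$.
\end{proposition}

\begin{proof}
We show by descending induction that each $b_j$ is bounded. Suppose $b_{j+1}\le\Lambda$ on $M\times[0,T)$; for $j=n$ this holds with $\Lambda=0$. Put $L=1+C_0(1+\Lambda)^2$, fix $t'<T$, and consider a minimum point of $G_j-L\phi$ on $M\times[0,t']$. If it occurs at a positive time, let $\tilde G$ be given by Lemma \ref{key} at that point. Then $\tilde G-L\phi$ also has a local minimum there, relative to $M\times[0,t']$. By \eqref{keyineq} and Lemma \ref{evol},
\[
0\ge P(\tilde G-L\phi)\ge-C_0(1+\Lambda)^2b_1+L(b_1-C)=b_1-LC .
\]
So at this point all principal curvatures are at least $(LC)^{-1}$, and $G_j\ge-j\log(LC)$. Consequently
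\[
G_j\ge\min\Big\{\min_MG_j(\cdot,0),\,-j\log(LC)\Big\}-L\operatorname*{osc}_{\Omega_0}\phi
\]
on $M\times[0,t']$, independently of $t'$. Since $\kappa_j^{\,j}\ge e^{G_j}$, the function $b_j$ is bounded, and the induction is complete.

By \eqref{arrival}, $|\bar\nabla\Theta|\le\eps_0^{-n\alpha}$ outside $\Omega_T$. Integrate along a path in $\Omega_0$ from $M_0$ to the first point where it meets $M_t$. This bounds $t$ by $\eps_0^{-n\alpha}$ times the intrinsic diameter of $\Omega_0$.
\end{proof}

With $b_1$ bounded, Lemma \ref{evol} gives
\begin{equation}\label{evol2}
|PF-HF|\le CF,\qquad |Pv-Hv|\le C .
\end{equation}
This is what is needed for Tso's argument \cite{Tso}.

\begin{lemma}\label{tso}
Let $V$ be a smooth vector field on $\Omega_0$, and let $\rho(t)>0$ be smooth and nonincreasing. If $v=\langle V,\nu\rangle\ge2\rho$ on $M\times[t_1,T)$, then $F\le Cv\rho^{-m}$ there.
\end{lemma}

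\begin{proof}
Let $G=\log F-\log(v-\rho)+m\log\rho$. At a new maximum the gradient terms coming from \eqref{Plog} cancel. Since $P\rho\le0$ and $v$ is bounded, \eqref{evol2} gives
\[
0\le PG\le H+C-\frac{Hv-C}{v-\rho}\le\frac{C-\rho H}{v-\rho}.
\]
Thus $F\le(H/n)^{n\alpha}\le C\rho^{1-m}$ and $e^G\le C$ at this point. Hence $G$ is bounded above.
\end{proof}

The next lemma plays the role of the comparison between inner and outer radii in \cite{CH}. Volumes $|\cdot|$ and diameters are Euclidean.

\begin{lemma}\label{spindle}
Every $o\in\Omega_T$ is the center of a normal coordinate ball $U\subset\Int\Omega_0$, on which Lemma \ref{coord} holds, such that for all $t\in[0,T]$ the set $\Omega_t\cap U$ is convex in the Euclidean sense and
\[
|\Omega_t\cap U|\ge c\,\diam(\Omega_t\cap U)^{2n+1}.
\]
\end{lemma}

\begin{proof}
Take $U$ as in Lemma \ref{coord}, with radius less than $1/\eps_0$. Join two points of $\Omega_t\cap U$ by a segment, or by a minor circular arc of curvature at most $\eps_0/4$. This curve stays in $U$. Suppose the minimum $s$ of $\Theta$ on it is less than $t$. Then the curve lies in $\Omega_s$ and touches $M_s$ at an interior point. This is impossible, because $\hat\kappa_1\ge\eps_0/2$ on $M_s\cap U$. So all these curves lie in $\Omega_t$. If the two points are at distance $d$, the midpoints of the curves fill an $n$-disc of radius at least $cd^2$ orthogonal to the segment. The volume bound follows by convexity.
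\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(i)}]
By Lemma \ref{nested} and Proposition \ref{lower}, it remains to show that $\Omega_T$ is a point. Suppose not. Being connected, $\Omega_T$ has no isolated points. By Lemma \ref{spindle} it is covered by finitely many coordinate balls $U_i$ such that $\Omega_T\cap U_i$ contains a Euclidean ball, with center $z_i$ and radius $\rho_i$, say. Let $V_i(y)=y-z_i$ in the coordinates of $U_i$. Convexity of $\Omega_t\cap U_i$ gives $V_i\cdot\hat\nu\ge\rho_i$, hence $\langle V_i,\nu\rangle\ge\rho_i/2$, on $M_t\cap U_i$.

Let $V=\sum\chi_iV_i$, where $\chi_i\ge0$ is smooth with compact support in $U_i$ and $\sum\chi_i=1$ near $\Omega_T$. Then $\langle V,\nu\rangle\ge c$ on $M_t$ for $t$ near $T$. Lemma \ref{tso}, with $\rho$ constant, bounds $F$. Together with Proposition \ref{lower} this gives $\eps_0\le\kappa_i\le C$ on $M\times[0,T)$.

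As $t\to T$, the hypersurfaces $M_t$ accumulate only on $\partial\Omega_T$, and Lemma \ref{reg} applies near each point of this compact set. So all derivatives of $h$ are bounded, and $X(\cdot,t)$ converges smoothly to a strictly convex immersion. The flow then extends past $T$, a contradiction.
\end{proof}

The converse is the usual passage from a convex foliation to a convex function; compare \cite[Section 2]{PSUZ}.

\begin{proof}[Proof of the converse in Theorem \ref{main}]
Suppose $M_t\to q$. Then $q$ is the only boundary point of $\Omega_T$. Since $\Omega_0\setminus\{q\}$ is connected, $\Omega_T=\{q\}$. Choose $t_1<t_2<T$ and $\phi_0\in C^\infty(\Omega_0)$ such that, near $\Omega_{t_1}$, $\phi_0$ equals $d(q,\cdot)^2$ and is strictly convex. We have
\[
\bar\nabla^2e^{-L\Theta}=Le^{-L\Theta}\big(L\,d\Theta\otimes d\Theta-\bar\nabla^2\Theta\big).
\]
By \eqref{arrival}, this is positive definite on the compact set $\{\Theta\le t_2\}$ when $L$ is large. Let $\chi$ be a smooth convex function which vanishes on $(-\infty,e^{-Lt_2}]$ and has $\chi'>0$ elsewhere. Then $\chi(e^{-L\Theta})$ is smooth and convex on $\Omega_0$, and strictly convex on $\{\Theta\le t_1\}$. For small $\eps>0$, $\chi(e^{-L\Theta})+\eps\phi_0$ is strictly convex on $\Omega_0$.
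\end{proof}

\section{The rescaled flow}

Let $\alpha\ge\frac1{n+2}$, and fix normal coordinates centered at $q$. We write $B$ for the closed unit ball of $\R^{n+1}$ and $d_H$ for the Hausdorff distance. By Lemmas \ref{coord} and \ref{spindle}, for $t$ in some interval $[t_*,T)$ the domain $\Omega_t$ is a smooth, strictly convex Euclidean body with the origin in its interior. Its support function $u(x,t)$, $x\in\Sn$, satisfies
\begin{equation}\label{pert}
u_t=-\psi\hat K^\alpha=-\psi\det(\nabla^2u+uI)^{-\alpha},
\end{equation}
where $\psi=\omega(K/\hat K)^\alpha$ and derivatives of $u$ are taken on $\Sn$. The same lemmas give $|\psi-1|\le C\diam\Omega_t\le C|\Omega_t|^{1/(2n+1)}$. Introduce the time variable
\[
\tau=-\frac1{n+1}\log\frac{|\Omega_t|}{|B|},
\]
which increases to $\infty$ as $t\to T$. After increasing $t_*$, we have
\begin{equation}\label{decay}
|\psi-1|\le C_*e^{-\tau/2}\le\tfrac14\qquad\text{on }[t_*,T).
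\end{equation}

Let $\cG$ be the group of affine maps $A(y)=z+Ly$, where $L$ is a positive multiple of the identity if $\alpha>\frac1{n+2}$, and any matrix with $\det L>0$ if $\alpha=\frac1{n+2}$. Put $\lambda(A)=(\det L)^{1/(n+1)}$. For $A\in\cG$ and fixed $t$, the family
\begin{equation}\label{rescale}
s\longmapsto A^{-1}\big(\Omega_{t+\lambda(A)^ms}\big)
\end{equation}
again solves \eqref{pert}, with the same values of $\psi$ at corresponding boundary points. This is clear for translations and dilations. For $\alpha=\frac1{n+2}$ it holds because $u_t/u$ and the centro-affine curvature $\hat K/u^{n+2}$ are invariant under $SL(n+1)$.

\subsection{Entropy}
Let $D\subset\R^{n+1}$ be a convex body, always with nonempty interior, and let $u_z$ be its support function with respect to $z\in\Int D$. The entropy of \cite{GN,AGN}, in scale invariant form, is $\cE(D)=\sup_z\cE(D,z)$, where
\[
\cE(D,z)=\frac{\alpha}{\alpha-1}\log\Big(\frac1{|\Sn|}\int_{\Sn}u_z^{1-\frac1\alpha}\,dx\Big)-\frac1{n+1}\log\frac{|D|}{|B|}.
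\]
For $\alpha=1$ the first term is replaced by the mean of $\log u_z$. We use three facts from \cite{AGN}.
\begin{enumerate}
\item[(E1)] $\cE(D)\ge0$, by the Blaschke--Santal\'o inequality. The supremum is attained at a unique point $z_e(D)\in\Int D$, which is the Santal\'o point if $\alpha=\frac1{n+2}$ \cite[Corollary 2.2 and its proof, Lemma 2.5]{AGN}.
\item[(E2)] If $\alpha>\frac1{n+2}$ and $|D|=|B|$, an upper bound for $\cE(D)$ bounds the outer radius of $D$ above and the inner radius below \cite[Proposition 2.7]{AGN}.
\item[(E3)] $\cE(D,z)\le\cE(D)-\min\{1,c|z-z_e(D)|^2\}$, with $c>0$ depending only on $n$, $\alpha$ and such bounds for the two radii \cite[Lemma 4.2]{AGN}.
\end{enumerate}
The quantity $\cE(D)+\frac1{n+1}\log|D|$ is translation invariant and monotone under inclusion, and it increases by $\log\lambda$ under dilation by $\lambda$. So $\cE$ is continuous with respect to $d_H$. If $D_k\to D$, then (E3), applied to $D_k$ and $z=z_e(D)$, shows that $z_e(D_k)\to z_e(D)$.

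For smooth strictly convex $D$ and $z=z_e(D)$, define
\[
d\sigma=\frac{u_z\,dx}{(n+1)|D|\hat K},\qquad f=\hat Ku_z^{-1/\alpha},\qquad
\cJ(D)=\frac{\|f\|_{L^{1+\alpha}(\sigma)}}{\|f\|_{L^1(\sigma)}} .
\]
Since $\sigma$ is a probability measure, $\cJ\ge1$. Moreover $\cJ$ is invariant under $\cG$. Indeed, $z_e$ is equivariant, $\sigma$ corresponds to the normalized cone volume measure on $\partial D$, and $f$ changes by a constant factor.

\subsection{Monotonicity inequality}

\begin{lemma}\label{mono}
The function $\cE(\Omega_t)+4C_*e^{-\tau/2}$ is nonincreasing on $[t_*,T)$, and
\[
\liminf_{t\to T}\cJ(\Omega_t)=1 .
\]
\end{lemma}

\begin{proof}
Fix a time and hold $z=z_e(\Omega_t)$ fixed. At that time, \eqref{pert} gives
\[
\frac{d\tau}{dt}=\int\psi f^\alpha\,d\sigma,\qquad
\frac d{d\tau}\cE(\Omega_t,z)=1-\frac{\int\psi f^{1+\alpha}\,d\sigma}{\int f\,d\sigma\int\psi f^\alpha\,d\sigma}.
\]
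Let $\eps=C_*e^{-\tau/2}\le\frac14$. Since $\int f^\alpha d\sigma\le\|f\|_{L^{1+\alpha}(\sigma)}^\alpha$, we get from \eqref{decay}
\[
\frac d{d\tau}\cE(\Omega_t,z)\le1-(1-2\eps)\cJ\le2\eps-\tfrac12(\cJ-1).
\]
At earlier times $\cE(\cdot)\ge\cE(\cdot,z)$, and equality holds at the chosen time. So the upper left Dini derivative in $\tau$ of the continuous function $\cE(\Omega_t)+4C_*e^{-\tau/2}$ is at most $-\frac12(\cJ-1)\le0$. This proves the monotonicity. If $\liminf\cJ>1$, the function would tend to $-\infty$, contrary to (E1).
\end{proof}

\begin{proposition}\label{subseq}
There are $t_k\to T$ and $A_k\in\cG$ with $d_H(A_k^{-1}\Omega_{t_k},B)\to0$.
\end{proposition}

\begin{proof}
Take $t_k\to T$ with $\cJ(\Omega_{t_k})\to1$. Choose $A_k\in\cG$ so that $D_k=A_k^{-1}\Omega_{t_k}$ has volume $|B|$, entropy point $0$, and uniformly bounded diameter. This is possible by Lemma \ref{mono} and (E2) if $\alpha>\frac1{n+2}$, and by John's theorem if $\alpha=\frac1{n+2}$. A subsequence converges to a convex body $D$, and $z_e(D)=0$. So the support functions $u_k$ converge uniformly to $u_D$, which is positive by (E1).

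Let $f_k,\sigma_k$ be associated with $D_k$, and put $\varphi_k=f_k/\|f_k\|_{L^1(\sigma_k)}$. Then
\[
\int\big(\varphi_k^{1+\alpha}-1-(1+\alpha)(\varphi_k-1)\big)\,d\sigma_k=\cJ(D_k)^{1+\alpha}-1\to0 .
\]
The integrand is at least $c\min\{|\varphi_k-1|,|\varphi_k-1|^2\}$, so $\int|\varphi_k-1|\,d\sigma_k\to0$. In terms of the surface area measure $dS_{D_k}=\hat K^{-1}dx$, this says that
\[
\frac{u_k^{1-1/\alpha}\,dx}{\int_{\Sn}u_k^{1-1/\alpha}\,dx}-\frac{u_k\,dS_{D_k}}{(n+1)|B|}\longrightarrow0
\]
in total variation. Surface area measures are weakly continuous, so $dS_D=c\,u_D^{-1/\alpha}dx$.

This density is positive and Lipschitz. By Caffarelli's regularity theory for the Minkowski problem \cite{Ca1,Ca2}, a convex body whose surface area measure has a positive H\"older density has a $C^{2,\beta}$ boundary with positive curvature. Schauder theory then shows that $D$ is smooth, and $\hat K^\alpha=c'u_D$. Closed embedded strictly convex solutions of this equation are spheres if $\alpha>\frac1{n+2}$ and ellipsoids if $\alpha=\frac1{n+2}$; see \cite{BCD}, and \cite{A03} for $n=1$. Thus $D=A(B)$ with $A\in\cG$, and we replace $A_k$ by $A_k\circ A$.
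\end{proof}

\subsection{$C^0$ estimates}
Under the Euclidean flow, the unit sphere has radius $R(s)=(1-ms)^{1/m}$ at time $s$. The next lemma says that closeness to this solution improves, modulo $\cG$, after a fixed amount of contraction.

\begin{lemma}\label{improve}
There are $\theta\in(0,\frac18)$, $\delta_0,c_0\in(0,1)$ and $C_1$, depending only on $n$ and $\alpha$, with the following property. Let $D_s$, $0\le s<\bar s$, be smooth strictly convex bodies which shrink to a point as $s\to\bar s$, and whose support function $u$ solves \eqref{pert}. Suppose that
\[
d_H(D_0,B)\le\delta\le\delta_0,\qquad|\psi-1|\le c_0\delta .
\]
Then $\bar s>s_*:=(1-\theta^m)/m$, and $d_H(D_s,R(s)B)\le C_1\delta$ for $0\le s\le s_*$. Moreover there is $A'(y)=z'+L'y$ in $\cG$ with $|z'|+|L'-I|\le C_1\delta$, $\lambda(A')\le2$ and
\[
d_H\big((A')^{-1}(\theta^{-1}D_{s_*}),B\big)\le\delta/2 .
\]
\end{lemma}

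\begin{proof}
Write $\theta=e^{-\ell}$, where $\ell\ge3$ will be fixed in Step 2. Constants $c,C$ may depend on $n,\alpha,\ell$, and $\delta_0,c_0$ are chosen last. We also use the time $\xi=-\log R(s)$, so that $s=s_*$ corresponds to $\xi=\ell$.

Let $\bar u$ solve \eqref{pert} with $\psi\equiv1$ and $\bar u(\cdot,0)=u(\cdot,0)$. This solution exists until it shrinks to a point. Write $\bar u=R(1+w)$. For small $\delta_0$, comparison with the spheres of initial radii $1\pm\delta$ shows that $\bar u$ exists for $\xi\le\ell+3$, and that
\begin{equation}\label{w0}
|w|\le2e^{m\xi}\delta\qquad(0\le\xi\le\ell+3).
\end{equation}

\emph{Step 1: estimates independent of the initial curvature.} In this step $F$ and $\kappa_i$ refer to the Euclidean solution $\bar u$. The Harnack inequality \cite{Chow91,AHarnack} states that $s^{n\alpha/m}F(x,s)$ is nondecreasing in $s$ for each fixed normal $x$. Integrating $\bar u_s=-F$, we get for $0<s<s'$
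\[
\frac{\bar u(x,0)-\bar u(x,s)}{ms}\le F(x,s)\le\Big(\frac{s'}s\Big)^{n\alpha/m}\,\frac{\bar u(x,s)-\bar u(x,s')}{s'-s}.
\]
With \eqref{w0}, this gives $c\le F\le C$ on the interval $[s_1,s_2]$ corresponding to $\frac14\le\xi\le\ell+2$.

The function $\log\kappa_1-n\log(s-s_1)$ attains its minimum over the times $s\in(s_1,s_2]$. At a minimum point, Lemma \ref{key} with $j=1$ and $C_0=0$ gives $\kappa_n\le C/(s-s_1)$. Hence, at that point,
\[
\kappa_1\ge K\kappa_n^{1-n}\ge c(s-s_1)^{n-1}\ge c(s-s_1)^n .
\]
So $\kappa_1\ge c(s-s_1)^n$ throughout, and $c\le\kappa_i\le C$ for $\frac12\le\xi\le\ell+2$. By Lemma \ref{reg}, $\|w\|_{C^8}\le C$ for $1\le\xi\le\ell$. Interpolation with \eqref{w0} yields
\begin{equation}\label{w2}
\|w\|_{C^2}\le C\delta^{3/4}\qquad(1\le\xi\le\ell).
\end{equation}

\emph{Step 2: linearization.} Put $\mathcal L=\alpha\Delta_{\Sn}+m$. By \eqref{w2}, for $1\le\xi\le\ell$,
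\[
w_\xi=1+w-\det\big(\nabla^2w+(1+w)I\big)^{-\alpha}=\mathcal Lw+O(\delta^{3/2}).
\]
The maximum principle gives $|w(\cdot,\ell)-e^{(\ell-1)\mathcal L}w(\cdot,1)|\le C\delta^{3/2}$.

On spherical harmonics of degree $d$, the operator $\mathcal L$ has eigenvalue $m-\alpha d(d+n-1)$, which equals $1-(n+2)\alpha$ for $d=2$. Let $\mathcal N$ be the span of the harmonics of degree at most $1$ if $\alpha>\frac1{n+2}$, and at most $2$ if $\alpha=\frac1{n+2}$. Then $\mathcal L$ is negative definite on $\mathcal N^\perp$. Let $Y$ be the orthogonal projection of $e^{(\ell-1)\mathcal L}w(\cdot,1)$ to $\mathcal N$. By \eqref{w0} at $\xi=1$ and the smoothing property of the heat semigroup,
\[
|Y|\le C\delta,\qquad |e^{(\ell-1)\mathcal L}w(\cdot,1)-Y|\le C'e^{-\beta\ell}\delta,
\]
where $C',\beta>0$ depend only on $n$ and $\alpha$, and not on $\ell$. Fix $\ell$ so that $C'e^{-\beta\ell}\le\frac18$.

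We can write $Y(x)=z'\cdot x+x\cdot Zx$, where $Z$ is symmetric, $|z'|+|Z|\le C\delta$, and $Z$ is scalar if $\alpha>\frac1{n+2}$. For small $\delta_0$, the map $A'(y)=z'+(I+Z)y$ belongs to $\cG$ and has $\lambda(A')\le2$. The support function of $A'(B)$ is $z'\cdot x+|x+Zx|=1+Y(x)+O(\delta^2)$. Therefore
\begin{equation}\label{exact}
|\theta^{-1}\bar u(\cdot,s_*)-u_{A'(B)}|\le\tfrac18\delta+C\delta^{3/2}.
\end{equation}

\emph{Step 3: the perturbed flow.} Let $\eps=c_0\delta$. The functions $\bar u(\cdot,(1\pm\eps)s)$ solve \eqref{pert} with $\psi\equiv1\pm\eps$. By the comparison principle,
\[
\bar u(\cdot,(1+\eps)s)\le u(\cdot,s)\le\bar u(\cdot,(1-\eps)s)\qquad(s\le s_*,\ s<\bar s).
\]
By \eqref{w0}, this gives $|u-R|\le C\delta$ for these $s$, and in particular $\bar s>s_*$. The speed bound of Step 1 gives $|u(\cdot,s_*)-\bar u(\cdot,s_*)|\le Cc_0\delta$. For small $c_0$ and $\delta_0$, it follows from \eqref{exact} that $d_H(\theta^{-1}D_{s_*},A'(B))\le\delta/4$. Since $(A')^{-1}$ is $2$-Lipschitz, the lemma follows.
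\end{proof}

\begin{proposition}\label{C0}
There are $\gamma=\gamma(n,\alpha)>0$ and a body $E$ as in Theorem \ref{main}\,{\rm(ii)} such that
\[
d_H\big(r(t)^{-1}\Omega_t,E\big)\le C\,r(t)^{2\gamma}\qquad\text{on }[t_*,T).
\]
\end{proposition}

\begin{proof}
We construct times $t_k\in[t_*,T)$ and maps $A_k(y)=z_k+L_ky$ in $\cG$ such that, with $\lambda_k=\lambda(A_k)$,
\begin{equation}\label{ind}
d_H(A_k^{-1}\Omega_{t_k},B)\le2^{-k}\delta_0,\qquad\lambda_k\le4^{-k}\lambda_0 .
\end{equation}
Proposition \ref{subseq} provides $t_0$ and $A_0$, with $\lambda_0$ so small that $C_*(2\lambda_0)^{1/2}\le c_0\delta_0$.

Suppose \eqref{ind} holds for some $k$. Then $e^{-\tau(t_k)}\le2\lambda_k$, so \eqref{decay} gives $|\psi-1|\le c_02^{-k}\delta_0$ on $[t_k,T)$. By \eqref{rescale}, Lemma \ref{improve} applies to $D_s=A_k^{-1}\Omega_{t_k+\lambda_k^ms}$ with $\delta=2^{-k}\delta_0$, and produces a map $A_k'(y)=z'_k+L'_ky$. Put
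\[
t_{k+1}=t_k+\lambda_k^ms_*,\qquad A_{k+1}(y)=A_k\big(\theta A'_k(y)\big).
\]
Then \eqref{ind} holds for $k+1$, because $\lambda_{k+1}\le2\theta\lambda_k\le\lambda_k/4$.

We have $L_{k+1}=\theta L_kL_k'$ with $|L_k'-I|\le C2^{-k}$. So there is an invertible $L_\infty\in\cG$ such that
\[
\theta^{-k}L_k=L_\infty+O(2^{-k}),\qquad\theta^{-k}\lambda_k=\lambda_\infty+O(2^{-k}),\qquad\lambda_\infty=\lambda(L_\infty)>0 .
\]
Since $|\Omega_{t_k}|\to0$, we have $t_k\to T$, and then $z_k\to0$ because $z_k\in\Omega_{t_k}$. Summing $z_{i+1}-z_i=\theta L_iz_i'$ over $i\ge k$ gives $|z_k|\le C\theta^k2^{-k}$. Also
\[
r(t_k)^m=ms_*\sum_{i\ge k}\lambda_i^m=\lambda_k^m\big(1+O(2^{-k})\big).
\]

Now let $t=t_k+\lambda_k^ms$ with $0\le s\le s_*$. Then $r(t)=\lambda_kR(s)(1+O(2^{-k}))$ and $\Omega_t=z_k+L_kD_s$, where $d_H(D_s,R(s)B)\le C2^{-k}$ and $\theta\le R(s)\le1$. Hence
\[
d_H\big(r(t)^{-1}\Omega_t,E\big)\le C2^{-k},\qquad E:=\lambda_\infty^{-1}L_\infty(B).
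\]
The body $E$ is a centered ellipsoid of volume $|B|$, and $E=B$ if $\alpha>\frac1{n+2}$. Since $r(t)$ is comparable to $\theta^k$, the claim holds with $\gamma$ defined by $\theta^{2\gamma}=\frac12$.
\end{proof}

\subsection{$C^2$ estimates}
We return to the Riemannian quantities. The test function for the lower speed bound is adapted from \cite[Section 5]{AGN}; see also \cite{CH}.

\begin{proposition}\label{C2}
On $M\times[t_*,T)$ we have $c\le r(t)\kappa_i\le C$ for all $i$.
\end{proposition}

\begin{proof}
Let $V$ be a smooth vector field on $\Omega_0$ which equals the coordinate position vector near $\Omega_{t_*}$. Then $v=\langle V,\nu\rangle=\omega^{-1}u$, so Proposition \ref{C0} gives $cr\le v\le Cr$. Lemma \ref{tso}, with $\rho=cr/2$, gives $F\le Cr^{1-m}$.

Next let $G=\log F+(2m-1)\log v-\log(T-t)$. At a new minimum, \eqref{Plog} and \eqref{evol2} give
\[
0\ge PG\ge-\frac Cv+\frac1{\alpha F(T-t)} .
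\]
So $F\ge cv/(T-t)$ at this point. As $T-t=r^m/m$, it follows that $e^G\ge cv^{2m}(T-t)^{-2}\ge c$ there. Thus $G$ is bounded below, which means that $F\ge cr^{1-m}$. We have shown that
\begin{equation}\label{Kbounds}
c\le r^nK\le C .
\end{equation}

Finally, $(\log r)'=-r^{-m}$. At a new minimum of $\log(r\kappa_1)$, Lemma \ref{key} with $j=1$ and Proposition \ref{lower} give
\[
0\ge\min\{1,\alpha^{-1}\}\kappa_n-C-\frac1{\alpha Fr^m}.
\]
Hence $r\kappa_n\le C$ at this point, and $r\kappa_1\ge c$ there by \eqref{Kbounds}. So $r\kappa_1\ge c$ everywhere. The upper bound now follows from \eqref{Kbounds}.
\end{proof}

\section{Convergence to a sphere or an ellipsoid}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(ii)}]
Fix $t$ near $T$ and put $\lambda=r(t)$. The hypersurfaces $\lambda^{-1}M_{t+\lambda^ms}$, $-1\le s\le0$, solve \eqref{flow} for the metric $\bar g_{ij}(\lambda y)\,dy^idy^j$. As $t\to T$, these metrics converge smoothly on compact sets to the Euclidean metric. By Proposition \ref{C0}, the hypersurfaces bound convex bodies close to $R(s)E$. By Proposition \ref{C2} and Lemma \ref{coord}, their principal curvatures in either metric lie in a fixed compact subset of $(0,\infty)$.

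Lemma \ref{reg} therefore bounds all derivatives of their local graph representations at $s=0$, uniformly in $t$. Since the Euclidean Gauss maps are uniformly nondegenerate,
\[
\|r(t)^{-1}u(\cdot,t)\|_{C^k(\Sn)}\le C_k\qquad\text{for all }k .
\]
By Proposition \ref{C0}, $\|r^{-1}u-u_E\|_{C^0}\le Cr^{2\gamma}$. The interpolation inequality $\|\cdot\|_{C^k}\le C_k\|\cdot\|_{C^0}^{1/2}\|\cdot\|_{C^{2k}}^{1/2}$ now gives $\|r^{-1}u-u_E\|_{C^k}\le C_kr^\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Since $N$ is diffeomorphic to $\R^{n+1}$, $M_0$ bounds a compact domain. The squared distance from a point is strictly convex on $N$. At a maximum point of this function on $M_0$, the principal curvatures with respect to the outer normal are positive. So $\nu$ is the outer normal, and Theorem \ref{main} applies.

(b) A compact connected oriented manifold with strictly convex boundary and nonnegative sectional curvature carries a strictly convex function. This is due to Eschenburg \cite{E}; see \cite[Lemma 2.1(c)]{PSUZ}. In the nonorientable case, take such a function on the orientation cover and average it over the deck group.

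(c) By \cite{E}, under these hypotheses the immersion $X_0$ extends to an immersion of a closed $(n+1)$-disc lying on the convex side of $M_0$. Extend it to a slightly larger open disc and pull back $\bar g$. Case (b) applies to the closed disc, and the local isometry maps the resulting flow to the solution of \eqref{flow} in $N$.
\end{proof}

\end{document}
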